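\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Traveling transonic flows with hollow vortex cores}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study traveling waves of the two-dimensional isentropic Euler equations that are irrotational outside finitely many cores of constant pressure or vacuum. The gas may be supersonic near the cores. We prove that every nondegenerate translating configuration of point vortices gives rise to shock-free waves of this kind at all small speeds, provided that the adiabatic exponent $\gamma$ and the core pressure satisfy an explicit non-resonance condition. For the vortex pair of Moore and Pullin the condition is also necessary. It holds for almost every core pressure and fails for a dense subset of the transonic range. With vacuum cores, pairs that are subsonic on their axis exist when $\gamma=5/3$ and do not exist when $\gamma=7/5$.
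\end{abstract}

\maketitle

\section{Introduction}

Consider a polytropic gas in the plane, governed by the isentropic Euler equations
\begin{equation}\label{euler}
\p_t\rho+\nabla\cdot(\rho\mathbf u)=0,\qquad
\p_t(\rho\mathbf u)+\nabla\cdot(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,
\end{equation}
where $p$ is proportional to $\rho^\gamma$ and $\gamma>1$. We study traveling waves $\mathbf u=U\mathbf e_1+v(x-Ut\mathbf e_1)$ that are irrotational outside disjoint compact sets $D_1,\dots,D_N$, the \emph{cores}. Let $\Omega$ be the complement of the cores, and write $z=x_1+ix_2$ and $v=qe^{i\theta}$. In suitable units, Bernoulli's law gives the density, pressure and Mach number in $\Omega$ as
\begin{equation}\label{gas}
\rho=(1-q^2)^\beta,\qquad p=\frac{(1-q^2)^{\beta+1}}{2(\beta+1)},\qquad M^2=\frac{2\beta q^2}{1-q^2},\qquad \beta:=\frac1{\gamma-1}.
\end{equation}
The flow is sonic at $q_*:=(1+2\beta)^{-1/2}$ and reaches vacuum at $q=1$. Given a \emph{core speed} $q_0\in(0,1]$, the problem is to find the cores and $v$ such that
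\begin{subequations}\label{problem}
\begin{alignat}{2}
&\nabla\cdot(\rho v)=0,\quad \nabla\times v=0 &\qquad&\text{in }\Omega,\label{bulk}\\
&v\text{ is tangential},\quad q=q_0&&\text{on }\p D_j,\label{bc}\\
&v=-U+O(|z|^{-2})&&\text{as }|z|\to\infty.\label{decay}
\end{alignat}
\end{subequations}
Filling the cores with gas of density $\rho(q_0)$, at rest in the moving frame, then gives a weak solution of \eqref{euler} in the whole plane with compactly supported vorticity. There are three cases:
\begin{enumerate}
\item[(Sub)] $q_0\le q_*$, so that the cores are at most sonic;
\item[(Tra)] $q_*<q_0<1$, so that each core is surrounded by supersonic gas;
\item[(Vac)] $q_0=1$, so that in addition the cores are empty.
\end{enumerate}
The last case is the compressible counterpart of a point vortex. Indeed, the radial flow $q=1/|z|$ becomes supersonic and then ends at a disk of vacuum (cf. \cite{taylor}).

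Whether a steady transonic flow can be free of shocks is an old question (cf. \cite{bers}). Special examples can be produced with the hodograph method of Chaplygin \cite{chaplygin}. Morawetz \cite{morawetz} showed, however, that a smooth transonic flow past a profile is destroyed by arbitrarily small changes of the profile. Existence theorems are available for nozzle flows \cite{wx} and for perturbations of spiral flows with nonzero radial velocity \cite{wxy}. In both, the gas passes through the sonic curve. Around a vortex the supersonic streamlines are closed, and the supersonic region is enclosed by the sonic curve and a free boundary.

Vortices have nevertheless long been regarded as a source of shock-free transonic flows. Barsony-Nagy, Er-El and Yungster \cite{bey} found such flows by matched asymptotics. Moore and Pullin \cite{mp} posed \eqref{problem} for a symmetric pair, the compressible version of Pocklington's hollow pair \cite{pocklington}, and computed transonic solutions in the hodograph plane. Further computations and expansions can be found in \cite{amp,leppington,ck}. These works are numerical or formal. Rigorous constructions of hollow vortices, such as \cite{cww,ms}, concern incompressible fluids. To our knowledge, neither existence nor nonexistence has been proved for \eqref{problem} in the cases (Tra) and (Vac).

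We approach the problem through an idea that Shatah, Walsh and Zeng \cite{swz} introduced for water waves. They perturb from a small radial vortex, scale the wave speed with the vortex strength, and cancel the far field with a vortex of opposite sign. The unknown core is fixed by a conformal map, and its linearization is diagonalized by Fourier series. All harmonics but the first can then be solved for, and the first determines the speed.

In \cite{swz} the Fourier multipliers of the higher harmonics are bounded away from zero. For a gas they are replaced by the Chaplygin functions
\begin{equation}\label{Sn}
S_n(q):=q^nF(n+l_n,-\beta-l_n;n+1;q^2),\qquad
l_n:=\tfrac12\Big(\sqrt{(1+2\beta)n^2+\beta^2}-n-\beta\Big),
\end{equation}
evaluated at $q_0$, where $F$ is the hypergeometric function. These oscillate when $q_0>q_*$, and a zero corresponds to a standing sound wave trapped around the core. We therefore face small divisors. Two facts make them manageable: the core problem is exactly linear in hodograph variables, and the other vortices force the $n$-th harmonic only at order $U^n$. Accordingly, we call $(\gamma,q_0)$ \emph{non-resonant} if
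\begin{equation}\label{NR}\tag{NR}
\inf_{n\ge2}|S_n(q_0)|^{1/n}>0.
\end{equation}

Our results may be summarized as follows. Precise statements appear in Section \ref{sec:frame}.

\begin{main}
\begin{enumerate}
\item If \eqref{NR} holds, then every nondegenerate translating configuration of point vortices is approximated by real-analytic solutions of \eqref{problem}, which exist for all small $U>0$.
\item Consider symmetric pairs for which the gas on the axis is subsonic in the moving frame and never moves backward in the frame at rest. Such a pair exists, at some speed, if and only if \eqref{NR} holds.
\item For each $\gamma$, condition \eqref{NR} holds for almost every $q_0$ and fails for a dense set of $q_0\in(q_*,1)$. In the case \emph{(Vac)} it holds for $\gamma=5/3$. For $\gamma=7/5$ there is no pair with vacuum cores that is subsonic on the axis.
\end{enumerate}
\end{main}

Thus shock-free transonic pairs exist for almost every core pressure, but they fill no interval of core pressures. For air with vacuum cores the obstruction lies in the twenty-first harmonic, where low-order expansions cannot detect it.

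Besides the scheme of \cite{swz}, we use several classical tools. The hodograph treatment of hollow cores follows \cite{mp}, and the reduction of subsonic flow to a Beltrami equation is described in \cite{bers}. Conservation laws built from solutions of the hodograph equations go back to Loewner \cite{loewner}. Arithmetic conditions in hyperbolic boundary value problems appear already in \cite{bd}.

We do not address uniqueness, and our existence theorem covers only small speeds. The necessity of \eqref{NR} requires no smallness, but we prove it only for the pairs described above.

Section \ref{sec:frame} sets up the problem and states the theorems. Section \ref{sec:modes} studies the modes of a single core. We construct the waves in Section \ref{sec:slow} and prove the converse in Section \ref{sec:pairs}. The appendix examines \eqref{NR} and lists our notation.

\section{Framework and main theorems}\label{sec:frame}

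By a \emph{solution} of \eqref{problem} we mean cores bounded by $C^1$ Jordan curves, a speed $U\in(0,q_*)$, and a field $v\in C^1(\Omega)\cap C^0(\overline\Omega)$ with $q<1$ in $\Omega$. A dot denotes $q\,d/dq$. In particular, $\dot\rho=-M^2\rho$.

\medskip
\noindent{\bf The equations in terms of one-forms.}
Where $q\neq0$, define real one-forms $\xi,\eta$ by $e^{-i\theta}dz=\xi+i\eta$. Then \eqref{bulk} says that
\[
q\xi=\re(\bar v\,dz)\quad\text{and}\quad \rho q\eta=\rho\im(\bar v\,dz)
\]
are closed. Since $d\xi=d\theta\wedge\eta$ and $d\eta=-d\theta\wedge\xi$, this is equivalent to
\begin{equation}\label{wedge}
dq\wedge\xi+q\,d\theta\wedge\eta=0,\qquad (1-M^2)\,dq\wedge\eta-q\,d\theta\wedge\xi=0.
\end{equation}
These equations make sense for any two maps $z,v$ defined on a surface, and they are linear in $z$ when $v$ is given. If $z$ is a diffeomorphism onto its image, then $v\circ z^{-1}$ solves \eqref{bulk}.

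\medskip
\noindent{\bf Legendre potential.}
Take $(q,\theta)$ as coordinates and set
\begin{equation}\label{legendre}
z=e^{i\theta}\big(\Phi_q+iq^{-1}\Phi_\theta\big)
\end{equation}
for a real function $\Phi$. Then
\[
\xi=\Phi_{qq}\,dq+q(\Phi_\theta/q)_q\,d\theta,\qquad
\eta=(\Phi_\theta/q)_q\,dq+q^{-1}(q\Phi_q+\Phi_{\theta\theta})\,d\theta .
\]
Hence \eqref{wedge} and \eqref{bc} reduce to the linear problem
\begin{equation}\label{Phi}
q^2\Phi_{qq}+(1-M^2)(q\Phi_q+\Phi_{\theta\theta})=0,\qquad
(q\Phi_q+\Phi_{\theta\theta})|_{q=q_0}=0.
\end{equation}
The radial vortex is $\Phi=\theta$, and the solutions $q\cos\theta$, $q\sin\theta$ translate it.

\medskip
\noindent{\bf Chaplygin functions.}
The number $l_n$ is the nonnegative root of $2l(l+n+\beta)=\beta n(n-1)$. Using this, one checks from the hypergeometric equation that $S_n$ is the solution of
\begin{equation}\label{chap}
\big(\dot S/\rho\big)^{\textstyle\cdot}=n^2(1-M^2)S/\rho
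\end{equation}
with $S\sim q^n$ at $q=0$. The parameters $a,b,c$ of $F$ in \eqref{Sn} satisfy $c-a-b=1+\beta>1$, so $S_n\in C^1([0,1])$.

\medskip
\noindent{\bf Point vortices.}
For distinct points $\zeta_j\in\C$ and nonzero numbers $a_j\in\C$ with $\sum a_j=0$ and $\sum\zeta_j=0$, put
\begin{equation}\label{w}
w(\zeta):=-1+\sum_{j=1}^N\frac{a_j}{\zeta-\zeta_j},\qquad V_j:=-1+\sum_{k\ne j}\frac{a_k}{\zeta_j-\zeta_k}.
\end{equation}
We call $(a_j^0,\zeta_j^0)$ a \emph{translating configuration} if $a_j^0=\Gamma_j/(2\pi i)$ with $\Gamma_j$ real, and all $V_j$ vanish. Point vortices of strengths $\Gamma_j$ at the $\zeta_j^0$ then move with velocity $\mathbf e_1$. The corresponding function $w^0$ is the conjugate of their velocity field in the moving frame. The configuration is \emph{nondegenerate} if $\det(\p V_j/\p\zeta_k)_{j,k<N}\neq0$.

\begin{theorem}[Slow waves]\label{thm:exist}
Assume \eqref{NR} and fix a nondegenerate translating configuration. There is $U_0>0$ such that for each $U\in(0,U_0)$, problem \eqref{problem} has a solution with the following properties.
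\begin{itemize}
\item[(i)] The curves $\p D_j$ are real-analytic, $v$ is real-analytic on $\overline\Omega$, and the circulation around $D_j$ is $U\Gamma_j$.
\item[(ii)] As $U\to0$, $\bar v/U\to w^0$ locally uniformly away from the $\zeta_j^0$. Moreover, for some points $z_0^j=\zeta_j^0+O(U^2)$,
\[
\p D_j=\Big\{z_0^j+\frac{U\Gamma_j}{2\pi i\,q_0}\,e^{i\theta}\big(1+O(U^2)\big):\theta\in\R\Big\}.
\]
\item[(iii)] If $q_0>q_*$, the supersonic region consists of $N$ annuli, each lying between a core and a closed analytic sonic curve.
\end{itemize}
\end{theorem}

\begin{remark}
The configuration $\zeta^0_{1,2}=\pm i$, $\Gamma_{1,2}=\pm4\pi$ is nondegenerate. So is any translating equilateral triangle, with arbitrary nonzero strengths of sum zero. In that case the determinant is a nonzero multiple of $\sum\Gamma_j\overline{\zeta_j^0}$, which vanishes only for equal strengths. The theorem therefore also produces transonic flows without symmetry.
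\end{remark}

\noindent{\bf Vortex pairs.}
A \emph{pair} is a solution with $N=2$, $D_1\subset\{x_2>0\}$, $D_2$ the mirror image of $D_1$, $v(\bar z)=\overline{v(z)}$, and $q\le q_*$ on the axis $\{x_2=0\}$. It is \emph{simple} if also $v\ge-U$ on the axis, where $v$ is real.

\begin{theorem}[Pairs]\label{thm:pair}
For $\gamma>1$ and $q_0\in(0,1]$ the following are equivalent:
\begin{itemize}
\item[(i)] condition \eqref{NR} holds;
\item[(ii)] simple pairs exist for all sufficiently small $U>0$;
\item[(iii)] a simple pair exists for some $U\in(0,q_*)$.
\end{itemize}
If $S_n(q_0)=0$ for some odd $n\ge3$, then there is no pair, simple or not.
\end{theorem}

\begin{proposition}[Resonances]\label{prop:res}
\begin{itemize}
\item[(a)] Condition \eqref{NR} always holds in the case \emph{(Sub)}.
\item[(b)] For each $\gamma$ it holds for almost every $q_0\in(q_*,1)$, while the zeros of the $S_n$ with $n$ odd are dense in $(q_*,1)$.
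\item[(c)] In the case \emph{(Vac)} it is equivalent to $\inf_{n\ge2}\operatorname{dist}(l_n,\mathbb Z)^{1/n}>0$. This holds for almost every $\gamma$ and for $\gamma=5/3$. For a dense set of $\gamma$, which includes $7/5$, $2$ and $3$, we have $S_n(1)=0$ for some odd $n\ge3$.
\end{itemize}
\end{proposition}

\section{Modes of a single core}\label{sec:modes}

Throughout this section $n\ge2$, and constants are independent of $n$. Separating variables in \eqref{Phi} gives
\begin{equation}\label{mode}
\ddot f=M^2\dot f+n^2(1-M^2)f .
\end{equation}
With $f=q^nF(q^2)$ this becomes the hypergeometric equation with parameters $n+\beta+l_n$, $-l_n$ and $n+1$. The solution that is regular at the origin is thus
\[
P_n:=q^nF(n+\beta+l_n,-l_n;n+1;q^2).
\]

\begin{lemma}\label{lem:P}
We have
\begin{equation}\label{PS}
\rho\,(n^2P_n-\dot P_n)=n(n-1)S_n,
\end{equation}
and $\rho P_n$ is bounded on $(0,1)$ for each $n$. For $0<q\le q_*$,
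\begin{equation}\label{Pbounds}
n(1-M^2)\le\dot P_n/P_n\le n,\qquad (\rho q)^n\le P_n\le q^n,\qquad S_n\ge\rho\,(\rho q)^n,\qquad \dot S_n>0.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ be the left side of \eqref{PS}. By \eqref{mode}, $\dot S=n^2\rho(\dot P_n-P_n)$, and a second differentiation shows that $S$ solves \eqref{chap}. Comparing leading terms at $q=0$ gives \eqref{PS}. Also $n^2(n^2-1)\rho P_n=\dot S+n^2S$, which is bounded.

The function $y=\dot P_n/(nP_n)$ satisfies
\[
\dot y=M^2y+n(1-M^2-y^2),\qquad y=1-\beta\tfrac{n-1}{n+1}q^2+O(q^4).
\]
Hence $1-M^2<y<1$ for small $q$. At $y=1$ we have $\dot y<0$. At $y=1-M^2\ge0$ we have $\dot y=(n+1)M^2(1-M^2)\ge0$, whereas $1-M^2$ has negative derivative. So $y$ stays between these two barriers up to $q_*$. This is the first bound, and the second follows by integration. The third follows from \eqref{PS}, and the last from integrating \eqref{chap}.
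\end{proof}

Let $\chi_n$ be the solution of \eqref{mode} with $\chi_n(q_0)=1$ and $\dot\chi_n(q_0)=n^2$, so that $\chi_n\cos n\theta$ and $\chi_n\sin n\theta$ solve \eqref{Phi}. When $q_0=1$ the equation is singular at $q_0$, and we take
\begin{equation}\label{chivac}
\chi_n:=q^nF(n+\beta+l_n,-l_n;\beta;1-q^2),
\end{equation}
which satisfies the same two conditions. The Wronskian $\Delta_n:=\rho(\chi_n\dot P_n-P_n\dot\chi_n)$ is constant. Write it as $\chi_n\rho(\dot P_n-n^2P_n)-\rho P_n(\dot\chi_n-n^2\chi_n)$ and let $q\to q_0$. Lemma \ref{lem:P} gives
\begin{equation}\label{wronsk}
\Delta_n=-n(n-1)S_n(q_0).
\end{equation}

The next lemma is the only place in the construction where \eqref{NR} is used. It says that at low speeds $\chi_n$ behaves like the incompressible mode $q^{-n}$, uniformly in $n$.

\begin{lemma}\label{lem:chi}
Assume \eqref{NR}.
\begin{itemize}
\item[(a)] For each $\delta\in(0,q_0)$, the $\chi_n$ extend holomorphically to a common neighborhood of $[\delta,q_0]$, on which $|\chi_n|\le C_\delta^n$.
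\item[(b)] There is $q_2\in(0,q_0)$ such that, for $0<q\le q_2$,
\[
|\dot\chi_n/\chi_n+n|\le Cnq^2\le n/2,\qquad |\chi_n(q)|\ge(Cq)^{-n}.
\]
\item[(c)] For $0<q\le q_0$ we have $|\chi_n|+|\dot\chi_n|+|\ddot\chi_n|\le(C/q)^n$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $q_0<1$, then $(n\chi_n,\dot\chi_n)$ solves a linear system with holomorphic coefficients of size $O(n)$, and Gronwall's inequality applies. If $q_0=1$, let $K=n+\beta+l_n\le Cn$ and note that $(\beta)_k\ge c\,k!/(1+k)$. For $|1-q^2|\le r^3<1$, the series in \eqref{chivac} is then bounded by
\[
C\sum_k(1+k)\Big(\frac{(K)_k}{k!}\Big)^2r^{3k}\le C_r\Big(\sum_k\frac{(K)_k}{k!}r^k\Big)^2=C_r(1-r)^{-2K}.
\]

(b) Fix $q_3<q_0$ with $M(q_3)^2\le1/4$. Integrating $(\chi_n/P_n)^{\textstyle\cdot}=-\Delta_n/(\rho P_n^2)$ gives, for $q<q_3$,
\[
J:=\frac{\rho P_n\chi_n}{\Delta_n}=I+\rho P_n^2\,\frac{\chi_n(q_3)}{\Delta_nP_n(q_3)},\qquad
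I:=\rho P_n^2\int_q^{q_3}\frac{ds}{s\rho(s)P_n(s)^2}.
\]
By (a), \eqref{Pbounds}, \eqref{wronsk} and \eqref{NR}, we have $|J-I|\le(Cq^2)^n$.

To estimate $I$, note that \eqref{Pbounds} gives $(q/s)^{2n}\le P_n(q)^2/P_n(s)^2\le(q/s)^3$ for $q\le s\le q_3$. Since $\rho$ is decreasing, the left inequality yields $2nI\ge1-(q/q_3)^{2n}$. For an upper bound, \eqref{Pbounds} also gives
\[
\frac1{s\rho P_n^2}\le\frac{1+Cs^2}{2n}\,\frac{d}{ds}\big(-P_n^{-2}\big).
\]
Integrating by parts, we find
\[
2nI\le1+C\Big(q^2+2\int_q^\infty s\,(q/s)^3\,ds\Big)=1+3Cq^2 .
\]
Therefore $2nJ=1+O(q^2)$ for $q\le q_2$, if $q_2$ is small. The first claim follows from $\dot\chi_n/\chi_n=\dot P_n/P_n-1/J$. The second follows from $\chi_n=\Delta_nJ/(\rho P_n)$ and \eqref{NR}.

(c) On $[q_2,q_0]$, use (a) and Cauchy's estimates. Evaluating the Wronskian at $q_3$ shows that $|\Delta_n|\le C^n$. On $(0,q_2]$, the bound then follows from $\chi_n=\Delta_nJ/(\rho P_n)$, \eqref{Pbounds}, (b) and \eqref{mode}.
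\end{proof}

\section{Slow waves with hollow cores}\label{sec:slow}

In this section we assume \eqref{NR} and fix a nondegenerate translating configuration. We prescribe $v$ on a parameter surface and solve for $z$.

\subsection{Reformulation}

For $q<q_*$ let
\[
\sigma:=\sqrt{1-M^2},\qquad \lambda(q):=q\exp\int_0^q\big(\sigma(s)-1\big)\frac{ds}s,\qquad W:=\lambda(q)e^{-i\theta}.
\]
Near the origin, $v\mapsto W$ is a real-analytic diffeomorphism with $W=\bar v(1+O(q^2))$. Since $dW/W=\sigma\,dq/q-i\,d\theta$, system \eqref{wedge} is equivalent to $dW\wedge(\xi+i\sigma\eta)=0$. Moreover,
\[
2(\xi+i\sigma\eta)=(1+\sigma)e^{-i\theta}dz+(1-\sigma)e^{i\theta}d\bar z .
\]
If $W$ is a nonconstant holomorphic function of a variable $\zeta$, then \eqref{wedge} becomes
\begin{equation}\label{beltrami}
z_{\bar\zeta}=\nu(W)\,\overline{z_\zeta},\qquad
\nu:=-\frac{1-\sigma}{1+\sigma}e^{2i\theta}=-\frac{2\beta v^2}{(1-q^2)(1+\sigma)^2}.
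\end{equation}
The coefficient $\nu$ is real-analytic in $W$ and vanishes to second order at $0$.

Let $\bp=(a_j,\zeta_j)_{j<N}$ range over a small closed ball centered at $\bp^0=(a_j^0,\zeta_j^0)_{j<N}$. The remaining $a_N,\zeta_N$ are determined by $\sum a_j=\sum\zeta_j=0$. We prescribe
\[
W=\ep\,w(\zeta),\qquad \ep:=\lambda(U),\qquad \nu_\infty:=\nu(-\ep)=O(U^2).
\]
Fix $R\ge8$ so large that $\{|w|>R/2\}$ has $N$ components, each containing one pole and mapped conformally onto $\{|t|<2\}$ by $t:=R/w$. Let $E_j\ni\zeta_j$ be the components of $\{|w|>R\}$, and let $\CO:=\{|w|<R\}$. Inverting \eqref{w} near $\zeta_j$ gives
\begin{equation}\label{taylor}
\zeta=\zeta_j+\frac{a_j}R\,t+\frac{a_jV_j}{R^2}\,t^2+\cdots\qquad\text{on }E_j.
\end{equation}
On $\p E_j$ we have $t=e^{i\theta}$ and $q=q_1$, where $\lambda(q_1)=R\ep$. Thus $q_1=RU(1+O(U^2))$. We expand the trace of $z$ as
\[
z|_{\p E_j}=\sum_{k\in\mathbb Z}z_k^j\,e^{ik\theta}.
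\]

We will solve \eqref{beltrami} in $\CO$ and replace each $E_j$ by the annulus $\{q_1\le q\le q_0\}$. Put $\chi_n^\pm:=(\dot\chi_n\pm n\chi_n)/q$. On the $j$-th annulus we use
\begin{equation}\label{Z}
Z^j:=z_0^j+z_1^j\,\frac{q_1}q\,e^{i\theta}
+\sum_{n\ge2}\frac{z^j_{n+1}\,\chi_n^-(q)\,e^{i(n+1)\theta}+\overline{z^j_{n+1}}\,\chi_n^+(q)\,e^{-i(n-1)\theta}}{\chi_n^-(q_1)} .
\end{equation}
If $z_1^j$ is imaginary, each term has the form \eqref{legendre} with $\Phi$ solving \eqref{Phi}. For the $n$-th term, $\Phi=2\chi_n\re(z_{n+1}^je^{in\theta})/\chi_n^-(q_1)$. The trace of $Z^j$ at $q=q_1$ agrees with that of $z$ precisely when $z_2^j=0$ and
\begin{equation}\label{match}
z^j_{1-n}=m_n\overline{z^j_{n+1}}\quad\text{for all }n\ge2,\qquad m_n:=\frac{\chi_n^+(q_1)}{\chi_n^-(q_1)}.
\end{equation}
By Lemma \ref{lem:chi}(b), $\sup_n|m_n|\le CU^2$.

As in \cite{swz}, we first solve for the higher harmonics.

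\begin{lemma}\label{lem:outer}
For small $U$ there is a function $z=\zeta+\nu_\infty\bar\zeta+g$ that solves \eqref{beltrami} in $\CO$ and satisfies \eqref{match} for every $j$. Here $g\in H^1_{\rm loc}(\C)$ has mean zero on the unit disk, and $\|\nabla g\|_{L^2(\C)}\le CU^2$. Each $z_k^j$ is continuous in $\bp$, and uniformly in $\bp$,
\begin{equation}\label{coeff}
z_0^j=\zeta_j+O(U^2),\qquad Rz_1^j=a_j+O(U^2),\qquad R^2z_2^j=a_jV_j+O(U^2).
\end{equation}
\end{lemma}

\begin{proof}
For $h\in L^2(\C)$, let $g$ be the normalized function with $g_{\bar\zeta}=h$ and $g_\zeta\in L^2$. By Plancherel's theorem, $\|g_\zeta\|_{L^2}=\|h\|_{L^2}$. With $z=\zeta+\nu_\infty\bar\zeta+g$, define
\[
\mathcal K(h):=-\nu_\infty+
\begin{cases}
\nu(\ep w)\,\overline{z_\zeta}&\text{in }\CO,\\[2pt]
\p_{\bar\zeta}\sum_{n\ge2}m_n\overline{z^j_{n+1}}\;\bar t^{\,n-1}&\text{in }E_j.
\end{cases}
\]
Because $\sum a_j=0$, in $\CO$ we have
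\[
|\nu(\ep w)|\le CU^2,\qquad |\nu(\ep w)-\nu_\infty|\le CU^2|w+1|\le CU^2(1+|\zeta|)^{-2}.
\]
The Dirichlet integral is conformally invariant. So the second expression in $\mathcal K$ has squared $L^2(E_j)$ norm
\[
\pi\sum_{n\ge2}(n-1)m_n^2|z^j_{n+1}|^2\le CU^4\sum_k|k||z_k^j|^2\le CU^4\|\nabla z\|^2_{L^2(E_j)},
\]
where the last step is Dirichlet's principle. Hence $\mathcal K$ is a real-affine map of $L^2(\C)$, with $\|\mathcal K(0)\|_{L^2}$ and Lipschitz constant both $O(U^2)$. It has a unique fixed point $h$, and $\|h\|_{L^2}\le CU^2$.

At the fixed point, \eqref{beltrami} holds in $\CO$. In $E_j$, the $H^1$ function $z-\sum m_n\overline{z^j_{n+1}}\,\bar t^{\,n-1}$ is holomorphic. Its trace thus has no negative harmonics, which is \eqref{match}. Estimate \eqref{coeff} follows from \eqref{taylor} and the Poincar\'e and trace inequalities.

It remains to check continuity. If $h=\p_{\bar\zeta}f$ with $f\in C_c^\infty$, the $z_k^j$ are continuous in $\bp$ and decay rapidly in $k$, uniformly in $\bp$. By dominated convergence, $\bp\mapsto\mathcal K(h)\in L^2$ is then continuous. Such $h$ are dense and our bounds are uniform, so $\mathcal K(h)$ and $z_k^j$ are jointly continuous in $(\bp,h)$. The fixed point of a uniform contraction inherits this continuity.
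\end{proof}

The conditions on the two remaining harmonics are not independent.

\begin{lemma}\label{lem:sum}
The solution in Lemma \ref{lem:outer} satisfies $\sum_jz_1^j=\sum_jz_2^j=0$.
\end{lemma}

\begin{proof}
By elliptic regularity, $z$ is smooth in $\CO$. The forms $q\xi$ and $\rho q\eta$ are closed there. So is the momentum flux $\mu:=v\rho q\eta-ip\,dz$, because $dp=-\rho q\,dq$ gives
\[
d\mu=i\rho v\,(dq\wedge\xi+q\,d\theta\wedge\eta)=0 .
\]
All three forms are combinations of $dz$ and $d\bar z$ whose coefficients are smooth in $v$, so they are also closed at the zeros of $w$. At infinity, each is an exact form plus $O(|\zeta|^{-2})|dz|$. Since $\nabla g\in L^2$, their integrals over a suitable sequence of large circles tend to zero.

By Stokes' theorem, which applies to $H^1$ maps, the integrals of each form over the $\p E_j$ sum to zero. On $\p E_j$ the quantities $q,\rho,p$ are constants that do not depend on $j$, and
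\begin{equation}\label{circ}
\oint q(\xi+i\eta)=q_1\oint e^{-i\theta}dz=2\pi i\,q_1z_1^j,\qquad
\oint\mu=-\frac{\rho q_1^2}{2i}\oint e^{2i\theta}d\bar z=2\pi\rho q_1^2\,\overline{z_2^j}.
\end{equation}
The lemma follows.
\end{proof}

\subsection{Proof of existence}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
\emph{Step 1: the reduced equation.} Consider the continuous map
\[
\mathcal G(\bp):=\Big(\frac{q_1}Uz_1^j-a_j^0,\ R^2z_2^j\Big)_{j<N}.
\]
By \eqref{coeff}, $\mathcal G=\mathcal G_0+O(U^2)$, where $\mathcal G_0(\bp):=(a_j-a_j^0,\ a_jV_j)_{j<N}$. The $V_j$ are translation invariant, so nondegeneracy implies that $\mathcal G_0$ is a diffeomorphism from a neighborhood of $\bp^0$ to a neighborhood of $0$. The map $y\mapsto y-\mathcal G(\mathcal G_0^{-1}(y))$ sends a closed ball of radius $CU^2$ into itself. Brouwer's theorem gives a zero $\bp=\bp^0+O(U^2)$ of $\mathcal G$, which we now fix. By Lemma \ref{lem:sum},
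\begin{equation}\label{low}
z_1^j=\frac{U\Gamma_j}{2\pi i\,q_1}\in i\R,\qquad z_2^j=0\qquad\text{for all }j\le N.
\end{equation}

\emph{Step 2: attaching the annuli.} The $z_k^j$ are bounded in $\ell^2$. Lemma \ref{lem:chi}(b) gives $q_1|\chi_n^-(q_1)|\ge n|\chi_n(q_1)|\ge n(Cq_1)^{-n}$, and also
\begin{equation}\label{decaymodes}
|\chi_n^\pm(q)|\le C(q_1/q)^{n/2}|\chi_n^-(q_1)|\qquad\text{for }q_1\le q\le q_2.
\end{equation}
By \eqref{decaymodes} and \eqref{mode}, the series \eqref{Z} converges with all derivatives for $q_1<q\le q_2$. By Lemma \ref{lem:chi}(a), it converges in a complex neighborhood of $[q_2,q_0]\times\R$ when $U$ is small. Thus $Z^j$ solves \eqref{wedge} for $q>q_1$, and the circle $q=q_0$ is mapped to a curve tangent to $v$. Lemma \ref{lem:chi}(c) shows further that, for a large constant $L$ and $Lq_1\le q\le q_0$,
\begin{equation}\label{radial}
Z^j=z_0^j+z_1^j\,\frac{q_1}q\,e^{i\theta}(1+r^j),\qquad
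|r^j|+|q\p_qr^j|+|\p_\theta r^j|\le C\Big(\frac{q_1}q\Big)^2\le\frac1{10}.
\end{equation}

Let $\Sigma$ be the surface obtained by attaching the $N$ annuli to $\CO$, and redefine $z$ to be $Z^j$ on the annuli. Through $W=\ep w$, the variable $\zeta$ remains a coordinate on the part $\Sigma':=\{|w|<3LR\}$ of $\Sigma$. By \eqref{match}, \eqref{low} and \eqref{decaymodes}, $Z^j(q,\cdot)$ converges in $L^2$ to the outer trace as $q\downarrow q_1$. Hence $z$ solves \eqref{beltrami} in $\Sigma'$ in the sense of distributions. This system is elliptic with analytic coefficients, so $z$ is real-analytic on all of $\Sigma$.

\emph{Step 3: the map $z$ is an embedding.} Let $f:=z-\zeta-\nu_\infty\bar\zeta$ on $\Sigma'$, so that $f=g$ in $\CO$. We claim that $f\to0$ in $L^2(\Sigma'\setminus\CO)$ as $U\to0$. The sequence $(z_k^j)_k$ converges in $\ell^2$ to the Taylor coefficients in \eqref{taylor} for $\bp^0$. For each fixed $n$, Lemma \ref{lem:chi}(b) gives, uniformly on $\Sigma'\setminus\CO$,
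\[
q_1/q=|t|+o(1),\qquad \chi_n^-(q)/\chi_n^-(q_1)=|t|^{n+1}+o(1),\qquad \chi_n^+(q)/\chi_n^-(q_1)=o(1).
\]
These ratios are bounded uniformly in $n$ by \eqref{decaymodes}, and the claim follows.

Now $f_{\bar\zeta}-\nu\overline{f_\zeta}=\nu-\nu_\infty$, and $\nu=\nu(\ep w)$ is $O(U^2)$ in $C^2(\Sigma')$. Apply interior elliptic estimates on disks of a fixed radius, using Poincar\'e's inequality on those contained in $\CO$. We obtain
\begin{equation}\label{close}
\sup_{|w|\le2LR}|\nabla(z-\zeta)|\to0,\qquad z-\zeta\to0\ \text{ locally uniformly on }\{|w|\le2LR\}.
\end{equation}
So $z$ is a local diffeomorphism on this set, and $|z|$ is comparable to $|\zeta|$ at infinity.

The rest of $\Sigma$ is covered by the annuli $\{Lq_1\le q\le q_0\}$. There, by \eqref{radial}, $\log(Z^j-z_0^j)$ differs from $-\log q+i\theta$ by a $2\pi$-periodic function whose Lipschitz constant in $(\log q,\theta)$ is at most $1/9$. Hence $Z^j$ embeds this annulus. The circle $q=q_0$ is mapped to an analytic Jordan curve, which bounds a compact set $D_j$, and the rest of the annulus is mapped outside $D_j$.

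Attach the disks $D_j$ to $\Sigma$ along these curves, and extend $z$ to them by the identity. The result is a proper local homeomorphism from a topological plane to $\C$. It is a covering map, and therefore a homeomorphism. Thus the $D_j$ are disjoint and $z:\Sigma\to\overline\Omega$ is an analytic diffeomorphism.

\emph{Step 4: conclusion.} The field $v\circ z^{-1}$ is analytic on $\overline\Omega$. It solves \eqref{bulk} by \eqref{wedge}, and at its finitely many zeros by continuity. It satisfies \eqref{bc} by Step 2, and \eqref{decay} because $w+1=O(|\zeta|^{-2})$. The circulations are given by \eqref{circ} and \eqref{low}. Part (ii) follows from \eqref{coeff}, \eqref{radial} and \eqref{close}, since $L$ may be taken arbitrarily large. Part (iii) holds because $q<q_1$ in $\CO$ and $q$ is a coordinate on the annuli.
\end{proof}

\section{Pairs of arbitrary speed}\label{sec:pairs}

\subsection{An integral identity}

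Set $S_0:=1$. For $n\ge0$ and $|s|\le q_*$, let $G_n(s):=s(\operatorname{sgn}s)^nS_n(|s|)$. This is an analytic function that behaves like $s^{n+1}$ at the origin.

\begin{lemma}\label{lem:identity}
For every pair and every $n\ge0$,
\begin{equation}\label{identity}
\int_\R\big(G_n(v(x_1))-G_n(-U)\big)\,dx_1=S_n(q_0)\oint_{\p D_1}\cos(n\theta)\,q\xi .
\end{equation}
The right side is nonzero for $n=0$ and vanishes for $n=1$.
\end{lemma}

\begin{proof}
Put $\alpha_0:=q\xi$ and, for $n\ge1$,
\[
\alpha_n:=S_n(q)\cos(n\theta)\,q\xi+\tfrac1n\dot S_n(q)\sin(n\theta)\,q\eta .
\]
The coefficients of $dx_1$ and $dx_2$ in $\alpha_n$ are analytic functions of $v$ for $q<1$ and are continuous up to $q=1$. Using \eqref{chap} and the closedness of $q\xi$ and $\rho q\eta$, we find
\[
d\alpha_n=\dot S_n\cos(n\theta)\big(dq\wedge\xi+q\,d\theta\wedge\eta\big)
+nS_n\sin(n\theta)\big((1-M^2)\,dq\wedge\eta-q\,d\theta\wedge\xi\big)
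\]
where $q\ne0$, and this vanishes by \eqref{wedge}. It follows that $\alpha_n$ is closed in all of $\Omega$.

Apply Stokes' theorem in $\Omega\cap\{x_2>0,\ |z|<r\}$. The form $q\eta$ vanishes along $\p D_1$ and along the axis, where $\alpha_n=G_n(v)\,dx_1$. By \eqref{decay}, the semicircle contributes $-2rG_n(-U)+O(1/r)$. Letting $r\to\infty$ gives \eqref{identity}.

Along $\p D_1$ we have $dz=e^{i\theta}\xi$, and $\xi=\pm|dz|$ with a constant sign. The integral on the right therefore equals $\pm q_0|\p D_1|$ for $n=0$, and $q_0\oint dx_1=0$ for $n=1$.
\end{proof}

\subsection{Proof of the characterization}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
\emph{(i) implies (ii).} Run the construction of Section \ref{sec:slow} for $\zeta^0_{1,2}=\pm i$ and $a^0_{1,2}=\mp2i$, with $a_1$ and $\zeta_1$ restricted to be imaginary. Then
\[
w=-1+\frac{2|a_1||\zeta_1|}{\zeta^2+|\zeta_1|^2},\qquad w(\bar\zeta)=w(-\bar\zeta)=\overline{w(\zeta)} .
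\]
The $m_n$ are real and $\nu(\overline W)=\overline{\nu(W)}$. So the fixed point problem in Lemma \ref{lem:outer} is invariant under $z\mapsto\overline{z(\bar\zeta)}$ and $z\mapsto-\overline{z(-\bar\zeta)}$. By uniqueness, its solution has both symmetries. The second makes every $z_k^1$ imaginary.

Hence $\mathcal G$ and $\mathcal G_0$ map the imaginary parameters into $(i\R)^2$, and Step 1 can be carried out in this real plane. The resulting flow is mirror symmetric, and its axis is the image of the real $\zeta$-axis. There $-1<w<5$, so $-U<v\le CU$. The flow is therefore a simple pair when $U$ is small.

Clearly (ii) implies (iii).

\emph{(iii) implies (i).} Consider any pair. By Lemma \ref{lem:identity} with $n=0$, $v$ is not identically $-U$ on the axis. Since it is continuous and tends to $-U$, there is an interval $\mathcal I$ of the axis on which $v$ stays in a compact subset of $(-q_*,q_*)\setminus\{0,\pm U\}$. Below, $c$ and $\kappa$ are positive constants that depend on the pair but not on $n$.

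Let $n\ge3$ be odd. Then $G_n$ and $G_1$ are even, and $G_1'(q)=2q\rho$ for $q>0$. By \eqref{chap}, the ratio $Q_n:=G_n'/G_1'=(S_n+\dot S_n)/(2q\rho)$ satisfies
\begin{equation}\label{convex}
Q_n'=(n^2-1)\,\frac{(1-M^2)S_n}{2\rho q^2}>0\qquad\text{on }(0,q_*).
\end{equation}
Consequently,
\begin{align*}
H_n(s)&:=G_n(s)-G_n(-U)-Q_n(U)\big(G_1(s)-G_1(-U)\big)\\
&\phantom{:}=\int_U^{|s|}G_1'(r)\big(Q_n(r)-Q_n(U)\big)\,dr
\end{align*}
is nonnegative for $|s|\le q_*$. By \eqref{convex} and the lower bound for $S_n$ in \eqref{Pbounds}, $H_n(v)\ge c\kappa^n$ on $\mathcal I$. Using \eqref{identity} for the indices $n$ and $1$, we obtain
\begin{equation}\label{lower}
c\kappa^n|\mathcal I|\le\int_\R H_n(v)\,dx_1\le q_0\,|\p D_1|\,|S_n(q_0)| .
\end{equation}
We have not used simplicity so far, so this also proves the last assertion of the theorem.

Now let the pair be simple and let $n\ge2$ be even. Set $H_n(s):=G_n(s)-G_n(-U)$. By \eqref{Pbounds}, $G_n'(s)=S_n(|s|)+\dot S_n(|s|)\ge S_n(|s|)$. Since $v\ge-U$, we again have $H_n(v)\ge0$ on the axis and $H_n(v)\ge c\kappa^n$ on $\mathcal I$. Thus \eqref{lower} holds for every $n\ge2$, which gives \eqref{NR}.
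\end{proof}

\appendix
\section{The non-resonance condition}

\begin{proof}[Proof of Proposition \ref{prop:res}]
Part (a) is immediate from \eqref{Pbounds}.

(b) Fix a compact interval $\mathcal J\subset(q_*,1)$, on which $M>1$. By Sturm's comparison theorem for \eqref{chap}, $S_n$ has at most $Cn$ zeros in $\mathcal J$, and at least one in every subinterval of length $C/n$. This proves density.

Next apply Gronwall's inequality to $(nS_n,S_n')$, starting from the lower bound \eqref{Pbounds} at $q_*$. We get $n|S_n|+|S_n'|\ge\kappa^n$ on $\mathcal J$ for some $\kappa>0$. On the set $\{q\in\mathcal J:|S_n|\le(\kappa/4)^n\}$ we therefore have $|S_n'|\ge\kappa^n/2$. Each component of this set has length at most $4^{1-n}$ and contains a zero of $S_n$ or an endpoint of $\mathcal J$. Its measure is thus at most $Cn4^{-n}$. By the Borel--Cantelli lemma, almost every $q_0$ belongs to only finitely many of these sets. Removing the countably many zeros of the $S_n$ gives \eqref{NR}.

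(c) Gauss's summation formula and the reflection formula give, for $n\geq 2$,
\[
S_n(1)=\frac{n!\,\Gamma(1+\beta)}{\Gamma(1-l_n)\,\Gamma(n+1+\beta+l_n)}
=\frac{\sin\pi l_n}{\pi}\cdot\frac{n!\,\Gamma(1+\beta)\,\Gamma(l_n)}{\Gamma(n+1+\beta+l_n)} .
\]
Since $l_n$ is comparable to $n$, Stirling's formula shows that the last factor lies between $C^{-n}$ and $C^n$. This proves the equivalence.

With $s_n:=\sqrt{(1+2\beta)n^2+\beta^2}$, we compute
\[
\p_\beta l_n=\frac{n^4-n^2}{2s_n(n^2+\beta+s_n)},
\]
which is comparable to $n$, locally uniformly in $\beta>0$. Hence the $\beta$ for which $l_n$ is an integer for some odd $n\ge3$ are dense. In a compact interval, the set where $\operatorname{dist}(l_n,\mathbb Z)\le2^{-n}$ has measure $O(2^{-n})$, and we conclude as in (b).

If $\gamma=5/3$, then $\beta=3/2$ and
\[
0<l_n-\frac{2n-3}4=\frac12\Big(\sqrt{4n^2+\tfrac94}-2n\Big)<\frac9{32n}.
\]
So $\operatorname{dist}(l_n,\mathbb Z)\ge\frac14-\frac9{64}$ for all $n\ge2$. Finally, the equation $2l(l+n+\beta)=\beta n(n-1)$ is solved by
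\[
(\beta,n,l)=(\tfrac52,21,14),\qquad(1,15,5),\qquad(\tfrac12,35,7).
\]
These correspond to $\gamma=7/5$, $2$ and $3$.
\end{proof}

\subsection*{Notation}
\begin{itemize}
\item $q_0$ is the speed on the cores, $q_*$ is the sonic speed, and $q_1$ is the speed on the matching curves $\p E_j$.
\item $\dot f=q\,df/dq$, while a prime denotes the ordinary derivative.
\item $F(a,b;c;\tau)=\sum_k\frac{(a)_k(b)_k}{(c)_k\,k!}\tau^k$, where $(a)_k=a(a+1)\cdots(a+k-1)$.
\item In Sections \ref{sec:modes} and \ref{sec:slow}, constants may depend on $\gamma$, $q_0$ and the configuration, but not on $n$ or $U$.
\item Closed curves are oriented counterclockwise.
\end{itemize}

\end{document}
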